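# The Gaussian confidence sphere for heavy-tailed means

Claude

*Autonomous unpublished manuscript*

**Abstract.** With probability $1-\delta$, the mean of $n$ Gaussian vectors lies within $\sqrt{\operatorname{tr}\Sigma/n}+\sqrt{2\|\Sigma\|\log(1/\delta)/n}$ of its expectation. Given bounds on $\operatorname{tr}\Sigma$ and $\|\Sigma\|$, we show that a polynomial-time estimator attains this radius for every distribution with finite covariance, up to a factor $1+o(1)$ as $\log(1/\delta)/n\to0$. No relation between the dimension and $\delta$ is needed. For uncentered second moments, a one-pass estimator attains the radius exactly, for every $n$ and $\delta$. We also give time-uniform versions and find the exact minimax error exponent in every fixed dimension.

## 1. Introduction

Let $X_1,\dots,X_n\in\mathbb R^d$ be i.i.d. with mean $\mu$ and covariance $\Sigma$, where $\|\Sigma\|\le\sigma^2$ and $\operatorname{tr}\Sigma\le\tau$. Write $L=\log(1/\delta)$ and $r=\tau/\sigma^2$. For Gaussian data, the sample mean satisfies
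$$|\hat\mu-\mu|\le\sqrt{\frac\tau n}+\sqrt{\frac{2\sigma^2L}n}\tag{1}$$
with probability at least $1-\delta$.

Chugg, Wang and Ramdas [8] construct time-uniform confidence spheres of this order for sub-Gaussian data. Under two moments, their radius has order $\sqrt{\mathbb E|X|^2L/n}$. The underlying question is whether heavy tails cost anything at all. Gupta, Hopkins and Price [13] pose it explicitly: can (1) be matched up to a factor $1+o(1)$?

### Previous results

The multivariate sharp-constant results below assume $L=o(n)$.

- **Dimension one.** The sharp constant is due to Catoni [5], and to Lee and Valiant [16] for unknown variance. The exact error exponent is due to Degenne and Mathieu [10]; see also van Parys and Zwart [20].
- **Up to constants.** Lugosi and Mendelson [18] attain a constant multiple of (1). Polynomial-time estimators are given in [7, 14]. The streaming estimator of [9] and the martingale estimator of [21] have weaker rates.
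- **All regimes.** The directional bounds of Catoni and Giulini [6], combined with Jung's theorem, lose a factor $\sqrt{2d/(d+1)}$; see [13].
- **Small dimension.** For $d\ll L$, [13] improves on Jung's factor. Recent work attains the Gaussian leading constant when $d=o(L)$, even with unknown scale; see [12] and the constructions compared there.
- **Very large dimension.** Lee and Valiant [17] attain the sharp constant when the effective rank is much larger than $L^2$.

To my knowledge, (1) was open throughout $L\lesssim r\lesssim L^2$, and also for $r\ll L\lesssim d$.

### New results

The estimators are given $\sigma$, $\tau$ and $\delta$.

**Theorem 1 (the Gaussian radius, exactly).** Let $n,d\ge1$ and $0<\delta<1$.

(a) Suppose the $X_t$ are i.i.d., $\mathbb EXX^\top\preceq\sigma^2I$ and $\mathbb E|X|^2\le\tau$. The estimator of Section 2 satisfies (1) with probability at least $1-\delta$. It is deterministic, makes one pass, stores $O(d^2)$ numbers, and solves one linear system per observation.

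(b) Suppose instead that $\mathbb E_{t-1}X_t=\mu$ and $\mathbb E_{t-1}X_tX_t^\top\preceq M_0$. Here $\mathbb E_{t-1}$ is expectation given the past, and $M_0$ is an unknown fixed matrix with $\|M_0\|\le\sigma^2$ and $\operatorname{tr}M_0\le\tau$. Then the conclusion of (a) holds for $L\ge r/4$. With suitable parameters, it holds for every $L$ with $4\tau/3$ in place of $\tau$ in (1).

**Theorem 2 (covariance bounds only).** Let the $X_t$ be i.i.d. with $\|\Sigma\|\le\sigma^2$ and $\operatorname{tr}\Sigma\le\tau$, and let $\delta\le1/2$.

(a) There is an absolute constant $C$ such that, for $n\ge CL$, a polynomial-time estimator satisfies
$$|\hat\mu-\mu|\le\Big(1+C(L/n)^{1/4}\Big)\Big(\sqrt{\tau/n}+\sqrt{2\sigma^2L/n}\Big)$$
with probability at least $1-\delta$.

(b) For each $\eta>0$ there are a constant $C_\eta$ and polynomial-time estimators $\hat\mu_t$ such that, with probability at least $1-\delta$, for all $t\ge C_\eta L$,
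$$|\hat\mu_t-\mu|\le(1+\eta)\Big(\sqrt{\tau/t}+\sqrt{2\sigma^2\log(C_\eta\log t/\delta)/t}\Big).$$

Part (a) answers the question of [13] in every regime. Neither constant in (1) can be lowered: the sample mean is minimax for isotropic Gaussians, and its error quantile is asymptotic to (1) when $L/r\to0$ or $L/r\to\infty$.

The last theorem covers confidence levels for which $L$ is not small compared with $n$.

**Theorem 3 (the exact exponent).** Suppose $\mathbb E_{t-1}X_t=\mu$, and that each conditional covariance has norm at most $\sigma^2$ and trace at most $r\sigma^2$, with $r\ge1$. For $R>0$ put $\mathcal E=\frac n2\log(1+R^2/\sigma^2)$. If $\mathcal E>r$, then
$$\tfrac12e^{-\mathcal E-\mathcal E/\sqrt n-\sqrt{2\mathcal E}}\ \le\ \inf_{\hat\mu}\ \sup_{\mathbb P}\ \mathbb P(|\hat\mu-\mu|>R)\ \le\ (e\mathcal E/r)^re^{-\mathcal E}.$$
The lower bound uses only i.i.d. laws. In particular, the minimax exponent per observation is $\frac12\log(1+R^2/\sigma^2)$ in every fixed dimension.

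**Limitations.** Unlike [12, 17], we do not adapt to unknown scale. When $r\asymp L$, the bound (1) exceeds the exact Gaussian quantile, and we do not determine the minimax radius there. The estimator of Theorem 3 is not claimed to be efficient.

### Method

We downweight observations online so that their weighted second-moment matrix stays below a moving barrier. The potential is in the spirit of Batson, Spielman and Srivastava [1]. This bounds the moment generating function of the error at every $\lambda\in\mathbb R^d$. We then integrate over a Gaussian $\lambda$, as in [6, 8]. That suffices for $L\ge r/4$.

For smaller $L$, applying the barrier to all of $\lambda$ loses too much. We split $\lambda$ into a typical part, treated by direct calculation, and a remainder, treated by the barrier. Talagrand's transport inequality pays for the remainder.

## 2. The estimator

Put $\theta=\sqrt{2L/r}$ and $Y_t=X_t/(\sigma\sqrt n)$. Let $\nu$ be $n$ times the law of $Y_1$. Then
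$$M:=\int yy^\top d\nu\preceq I,\qquad \operatorname{tr}M\le r.$$

There are two parameter settings. Each specifies a map $z=z(y)$, and we write $Z_t=z(Y_t)$.

**Setting A, used when $\theta\ge0.7$.** Take numbers $U>1$ and $2/3<\beta\le U$, specified in Section 3, and set
$$z=y,\quad p=6,\quad b=1,\quad \gamma=\frac1\beta-\frac1U,\quad h(z)=\gamma|z|^2.$$

**Setting B, used when $\theta<0.7$.** With $s=\theta/(1+\theta)$, set
$$z=\frac y{1+|y|^2},\quad p=3,\quad U=\frac1s+\frac14,\quad b=sU,\quad \gamma=-\frac1U,\quad h(z)=-s|z|^2+\frac{s|z|^4}{2U}.$$

Let $u_t=U-b+bt/n$ and $V_0=0$. For $t=1,\dots,n$, compute
$$\ell_t=Z_t^\top(u_tI-V_{t-1})^{-1}Z_t,\qquad q_t=\frac{b\ell_t+h(Z_t)}p,\qquad w_t=\frac1{1+q_t},$$
$$V_t=V_{t-1}+v(w_t)Z_tZ_t^\top,\qquad\text{where }\ v(w)=\frac{w+w^2+\dots+w^p}p.$$
The output is
$$\hat\mu=\frac\sigma{\sqrt n}\sum_tw_tZ_t.$$

The normalized error is $S=\sqrt n(\hat\mu-\mu)/\sigma=\sum_tw_tZ_t-\int y\,d\nu$. The bound (1) says that $|S|\le(1+\theta)\sqrt r$. By Markov's inequality, it holds with probability at least $1-e^{-L}$ whenever
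$$\mathbb E\exp\Big(\frac{\theta|S|^2}{2(1+\theta)}\Big)\le e^{\theta r/2}.\tag{2}$$

**Lemma 4.** In both settings, $q_t\ge0$ and $V_t\prec u_tI$. Suppose $g$ is integrable and
$$\frac{e^{\xi(z,w)}-1}w\le g(z)\qquad\text{for all $z$ and }0<w\le1.$$
Then
$$\mathbb E\exp\Big(\sum_t\xi(Z_t,w_t)+\frac{1/U+\gamma}p\operatorname{tr}V_n\Big)\le\exp\Big(K+\int g(z)\,d\nu\Big),$$
where
$$K=\frac1p\int\Big(|z|^2\log\frac U{U-b}+h(z)\Big)d\nu.$$

*Proof.* Assume $V_{t-1}\prec u_{t-1}I$, and drop the subscript $t$. We first show that $q\ge0$ and
$$(1-v\ell)e^{-\gamma v|Z|^2}\ge1-pvq=w^p.\tag{3}$$
The equality is the definition of $v=v(w)$.

In Setting A, clearly $q\ge0$ and $1-v\ell\ge1-pvq>0$. Hence the left side of (3) is at least $(1-v\ell)(1-vh)\ge1-pvq$.

In Setting B, put $k=|Z|^2/U$. Then $\ell\ge k$, so $pq=b(\ell-k+k^2/2)\ge0$. Since $|Z|^2\le1/4$ and $v\le1$, we have $e^{-vk}\ge1-1/(4U)=1/b$. Therefore
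$$e^{-vk}pvq\ge v\ell-vk+(vk)^2/2\ge v\ell+e^{-vk}-1,$$
which rearranges to (3).

By (3), $v\ell<1$. Thus $V_t\prec u_tI$, completing the induction.

Now define
$$\Psi_t=\frac1p\big[-\log\det(I-V_t/u_t)+\gamma\operatorname{tr}V_t\big].$$
Let $\Psi_t^-$ be the same expression with $V_{t-1}$ in place of $V_t$. The rank-one determinant formula and (3) give
$$e^{\Psi_t-\Psi_t^-}\le1+q_t.$$

Let $D=(u_tI-V_{t-1})^{-1}-I/u_t\succeq0$. For $a\ge0$, the function $u\mapsto-\log(1-a/u)$ is convex on $u>a$. Applying this to the eigenvalues of $V_{t-1}$ gives
$$\Psi_{t-1}-\Psi_t^-\ge\frac b{pn}\operatorname{tr}D.$$
Since $\mathbb E_{t-1}Z_tZ_t^\top\preceq I/n$, it follows that
$$\mathbb E_{t-1}q_t\le\Psi_{t-1}-\Psi_t^-+K_t,\qquad K_t:=\frac1p\,\mathbb E_{t-1}\Big[\frac{b|Z_t|^2}{u_t}+h(Z_t)\Big].$$

By hypothesis, $(1+q_t)e^{\xi(Z_t,w_t)}\le1+q_t+g(Z_t)$. Taking conditional expectations and using $1+a\le e^a$, we obtain
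$$\mathbb E_{t-1}e^{\xi(Z_t,w_t)+\Psi_t-\Psi_{t-1}}\le\exp\big(K_t+\mathbb E_{t-1}g(Z_t)\big).\tag{4}$$
Iterate (4). To finish, use $\sum_tb/(nu_t)\le\log\frac U{U-b}$ and $\Psi_n\ge\frac1p(1/U+\gamma)\operatorname{tr}V_n$. ∎

## 3. The case $\theta\ge0.7$, and martingales

The next lemma extends Delyon's inequality [11],
$$e^{x-x^2/6}\le1+x+x^2/3,\tag{5}$$
which is the case $w=1$. Related extensions appear in [3].

**Lemma 5.** For $p=6$, $0<w\le1$ and $x\in\mathbb R$,
$$e^{wx-v(w)x^2/6}\le1+wx+wx^2/3.$$

*Proof.* Let $G=v(w)/w$. The right side is positive. Let $f(x)$ be its logarithm minus the exponent on the left. Then $f(0)=0$ and
$$(1+wx+wx^2/3)f'(x)=\frac{wx}9\big[wGx^2-3w(1-G)x+3(2+G-3w)\big].$$
The bracket has discriminant $3w[4-(4-3w)(1+G)^2]$. Expansion gives
$$36\big[(4-3w)(1+G)^2-4\big]=(1-w)\big(52-39w-21w^2-2w^3+18w^4+39w^5+5w^6+6w^7+6w^8+5w^9+3w^{10}\big).$$
This is nonnegative, because $52-39w-2w^3\ge11$ and $18w^4-21w^2>-7$. So the bracket is nonnegative, and $f$ is minimized at $0$. ∎

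Use Setting A. For $\lambda\in\mathbb R^d$, apply Lemma 4 with $x=\lambda\cdot z$, $\xi=wx-v(w)x^2/6$ and $g=x+x^2/3$:
$$\mathbb E\exp\Big(\lambda\cdot S-\frac16\lambda^\top V_n\lambda+\frac{\operatorname{tr}V_n}{6\beta}\Big)\le\exp\Big(K+\frac13\lambda^\top M\lambda\Big).$$

Integrate over $\lambda\sim N(0,I/\beta)$. On the left, the resulting factor $\det(I+V_n/(3\beta))^{-1/2}$ is at least $e^{-\operatorname{tr}V_n/(6\beta)}$, and $V_n\preceq UI$. On the right, use
$$-\log\det(I-cM)\le-\log(1-c)\operatorname{tr}M\qquad(0\le c<1),\tag{6}$$
which follows from convexity and $0\preceq M\preceq I$. The result is
$$\mathbb E\exp\frac{|S|^2}{2(\beta+U/3)}\le e^{r\phi},\qquad \phi=-\frac12\log\Big(1-\frac2{3\beta}\Big)+\frac16\log\frac U{U-1}+\frac\gamma6.\tag{7}$$

Put $\vartheta=\max(\theta,1)$ and choose
$$U=1+\frac1{2\vartheta},\qquad\beta=\frac23+\frac5{6\vartheta}.$$
Then $\beta+U/3=1+1/\vartheta$ and $0\le\gamma\le(\vartheta-1)/2$. By concavity,
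$$\phi\le\frac12\log\Big(1+\frac{4\vartheta}5\Big)+\frac16\log(1+2\vartheta)+\frac{\vartheta-1}{12}\le0.477+\frac5{12}(\vartheta-1).$$

If $\theta\ge1$, then $\phi\le\theta/2$, and (2) holds. If $0.7\le\theta\le1$, Markov's inequality gives
$$|S|^2\le4(L+0.477r)=(2\theta^2+1.908)r$$
with probability at least $1-e^{-L}$. This is at most $(1+\theta)^2r$, because $(1-\theta)^2\le0.092$. So Theorem 1(a) holds for $\theta\ge0.7$.

**Proof of Theorem 1(b).** Put $M=M_0/\sigma^2$. Inequality (4) uses only conditional moments, so (7) remains valid. This covers $\theta\ge0.7$, and hence $L\ge r/4$.

Otherwise put $r'=4r/3$, $\theta'=\sqrt{2L/r'}$ and $s=\theta'/(1+\theta')\le1/2$. Use Setting A with $U=\beta=3/(4s)$, so that $\beta+U/3=1/s$. For $0<c\le4/3$,
$$-\log(1-cs)\le cs+\frac{(cs)^2}{2(1-cs)}\le\frac{cs}{1-s}=c\theta'.$$
Thus $\phi\le(\frac12\cdot\frac89+\frac16\cdot\frac43)\theta'=\frac23\theta'$. This gives (2) with $(r',\theta')$ in place of $(r,\theta)$. ∎

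## 4. The case $\theta<0.7$

Write $R_2(x)=e^x-1-x$ and $R_3(x)=R_2(x)-x^2/2$. Define
$$B(x)=\begin{cases}x^2/2,&x\le0,\\[2pt] \frac{31}{28}x^2e^{x^2/4},&x>0.\end{cases}$$

**Lemma 6.** If $x=x_0+x_1$ and $0<w\le1$, then
$$\frac{e^{wx-w^2x_1^2/6}-1-wx}w\le\frac{x^2}2+R_3(x_0)+B(x_0)(x_1)_+.$$

*Proof.* By convexity, the left side is always at most
$$R_2(wx)/w\le R_2(x)=x^2/2+R_3(x).$$
Since $R_3'=R_2\ge0$, this settles the case $x_1\le0$.

*Case $x_0\le0<x_1$.* On $[x_0,0]$ we have $R_3'\le x_0^2/2$. Hence
$$R_3(\min(x,0))\le R_3(x_0)+B(x_0)x_1.$$
This settles $x\le0$. If $x>0$, then $x_1\ge x$, so (5) bounds the left side by $x^2/3$. The last display then shows that the right side is at least $x^2/2$.

*Case $x_0,x_1>0$.* Scaling $(x_0,x_1)$ by $w$ multiplies each term on the right by at most $w$. So it suffices to treat $w=1$. For $t\ge0$,
$$e^{t-t^2/6}-1-t\le\min(t^2/3,\ 3t/7).$$
The first bound is (5). For the second, the derivative of $\log(1+10t/7)-t+t^2/6$ has the sign of $(2t-1)(5t-9)$. The function vanishes at $0$, and its value at $9/5$ is $\log(25/7)-1.26>0$.

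Split $e^{x_0}$ into $\min(e^{x_0},\frac32)$ and $(e^{x_0}-\frac32)_+$. Using the first bound for the first part and the second for the second gives
$$e^{x-x_1^2/6}\le e^{x_0}(1+x_1)+\tfrac12x_1^2+\tfrac37\big(e^{x_0}-\tfrac32\big)_+x_1.$$
This is the claimed inequality with $R_2(x_0)+\frac37(e^{x_0}-\frac32)_+$ in place of $B(x_0)$. Since $x_0-\frac12\le x_0^2/2$, this coefficient is at most $\frac{10}7R_2(x_0)+\frac3{14}x_0^2$. By Hoeffding's lemma,
$$\frac{2R_2(x_0)}{x_0^2}=\int_0^12(1-t)e^{tx_0}dt\le e^{x_0/3+x_0^2/8}\le e^{2/9}e^{x_0^2/4}\le\tfrac54e^{x_0^2/4}.$$
So the coefficient is at most $B(x_0)$. ∎

We use Talagrand's Gaussian transport inequality [19] in the dual form of Bobkov and Götze [4]. If $H\succ0$, $\lambda\sim N(0,H^{-1})$, and $F$ is continuous with $\mathbb E|F(\lambda)|<\infty$, then
$$\mathbb E\exp\Big(\inf_{\lambda_0}\big\{F(\lambda_0)+\tfrac12(\lambda-\lambda_0)^\top H(\lambda-\lambda_0)\big\}\Big)\le e^{\mathbb EF(\lambda)}.\tag{8}$$

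Now use Setting B. Put
$$N=\int zz^\top d\nu\preceq I,\qquad H=\frac Is-N\succeq\frac I\theta,\qquad \alpha=\frac1{2s}-\frac U6=\frac1{3\theta}+\frac7{24}>\frac12.$$
As functions of $y$, define
$$\varepsilon=|y|^2,\qquad m=1+\varepsilon,\qquad A=\alpha m^2-\tfrac12>0.$$
Thus $y=mz$ and $|z|^2=\varepsilon/m^2$. All integrands below are taken to be zero at $y=0$.

### Step 1: split the direction

Write $\lambda=\lambda_0+\lambda_1$ arbitrarily, and let $x_j=\lambda_j\cdot z$ and $x=x_0+x_1$. Apply Lemma 4 with $\xi=wx-w^2x_1^2/6$, taking $g$ to be $x$ plus the right side of Lemma 6.

For $p=3$ we have $v(w)\ge w^2$. Hence $\sum_tw_t^2(\lambda_1\cdot Z_t)^2\le U|\lambda_1|^2$. Also $\lambda\cdot y=x+\varepsilon x$. Therefore
$$\log\mathbb Ee^{\lambda\cdot S}\le K+\frac U6|\lambda_1|^2+\int\Big[\frac{x^2}2+R_3(x_0)-\varepsilon x_0+B(x_0)(x_1)_+-\varepsilon x_1\Big]d\nu.$$

With $B=B(x_0)$, considering the two signs of $x_1$ gives
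$$B\,(x_1)_+-\varepsilon x_1-Ax_1^2\le\frac{\max\{\varepsilon^2,(B-\varepsilon)^2\}}{4A}\le\frac{\varepsilon^2+B^3/(8\varepsilon)}{4A}.$$
The last step uses $B(B-4\varepsilon)^2\ge0$. Moreover,
$$\frac U6|\lambda_1|^2+\int Ax_1^2\,d\nu=\lambda_1^\top\Big(\frac U6I+\alpha M-\frac N2\Big)\lambda_1\le\frac12\lambda_1^\top H\lambda_1.$$

Since the splitting was arbitrary,
$$\log\mathbb Ee^{\lambda\cdot S}\le K+\frac12\lambda^\top N\lambda+\inf_{\lambda_0}\Big\{F(\lambda_0)+\frac12(\lambda-\lambda_0)^\top H(\lambda-\lambda_0)\Big\},$$
where
$$F(\lambda_0)=\int\Big[R_3(x_0)-\varepsilon x_0+\frac{\varepsilon^2+B(x_0)^3/(8\varepsilon)}{4A}\Big]d\nu.$$

Exponentiate and integrate over $\lambda\sim N(0,sI)$. The factor $e^{\lambda^\top N\lambda/2}$ turns this law into $N(0,H^{-1})$, with normalizing constant $\det(I-sN)^{-1/2}$. The function $F$ is continuous, and the moment bounds of Step 2 show that it is integrable. So (8) gives
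$$\log\mathbb Ee^{s|S|^2/2}\le K-\frac12\log\det(I-sN)+\mathbb EF(\lambda_0),\qquad\lambda_0\sim N(0,H^{-1}).\tag{9}$$

### Step 2: Gaussian moments

For fixed $y$, the variable $x_0$ is centered Gaussian with variance at most $\omega:=\theta|z|^2\le0.175$. Thus $\mathbb Ex_0=0$ and
$$\mathbb ER_3(x_0)\le R_2(\omega/2)\le\frac{\omega^2}8e^{\omega/2}\le\frac{\omega^2}7.$$
Treating the two signs of $x_0$ separately,
$$\mathbb EB(x_0)^3\le\Big[\frac{15}{16}+\frac{15}2\Big(\frac{31}{28}\Big)^3\Big]\frac{\omega^3}{(1-3\omega/2)^{7/2}}\le11.2\,\omega^3m^4.$$
For the last step, put $t=1/m$. Convexity gives $1-t^{1.05}\ge1.05\,t(1-t)\ge3\omega/2$, so $(1-3\omega/2)^{-7/2}\le m^4$.

Consequently,
$$\mathbb EF(\lambda_0)\le\int\Big[\frac{\theta^2|z|^4}7+\frac{\varepsilon^2}{4A}\Big(1+\frac{1.4\theta^3}{m^2}\Big)\Big]d\nu.\tag{10}$$

The definition of $K$, the bound $1/U\le s$, and (6) applied to $N$ give
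$$K-\frac12\log\det(I-sN)\le\int\Big[\Big(\frac56\log(1+\theta)-\frac s3\Big)|z|^2+\frac{s^2|z|^4}6\Big]d\nu.\tag{11}$$

### Step 3: add the terms

We have
$$\frac56\log(1+\theta)-\frac s3\le\frac\theta2-\frac{\theta^2}{12},$$
because the difference vanishes at $0$ and has derivative $\frac{\theta^2(1-\theta)}{6(1+\theta)^2}\ge0$. Also $|z|^4\le\varepsilon|z|^2$ and
$$\frac{s^2}6+\frac{\theta^2}7\le\frac\theta{24}+\frac\theta{10}\le\frac\theta7.$$

Define
$$P=\frac{4A\theta}{m^2}=\frac43+\frac{7\theta}6-\frac{2\theta}{m^2},\qquad Q=\frac67+\frac\varepsilon2+\frac\theta{12\varepsilon}.$$
Then $(\frac\theta2-\frac{\theta^2}{12}+\frac{\theta\varepsilon}7)|z|^2=\frac{\theta\varepsilon}2-\frac{\theta\varepsilon^2}{m^2}Q$. So (9)–(11) yield
$$\log\mathbb Ee^{s|S|^2/2}\le\int\Big[\frac{\theta\varepsilon}2-\frac{\varepsilon^2}{4A}\Big(PQ-1-\frac{1.4\theta^3}{m^2}\Big)\Big]d\nu.$$
Since $\int\varepsilon\,d\nu\le r$, inequality (2) follows once we show
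$$PQ\ge1+1.4\theta^3/m^2\qquad(0\le\theta\le0.7,\ \varepsilon>0).\tag{12}$$

If $m^2\ge12/7$, then $P\ge4/3$ and $\varepsilon>0.3$, so $Q>1$. The right side of (12) is below $1.29$, and (12) holds.

If $m^2<12/7$, then $PQ$ is concave in $\theta$ and the right side is convex. It therefore suffices to check the endpoints. At $\theta=0$, we have $PQ\ge8/7$. At $\theta=0.7$, using $m^2\ge1+2\varepsilon$ and $2.15Q>1$,
$$\begin{aligned}m^2(PQ-1)&=(2.15m^2-1.4)Q-m^2\\&\ge(0.75+4.3\varepsilon)Q-1-2\varepsilon\\&\ge-0.107+2.06\,\varepsilon+0.04375/\varepsilon\ \ge\ 0.493.\end{aligned}$$
The last step is the arithmetic–geometric mean inequality. Since $1.4(0.7)^3=0.4802$, (12) holds. This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

(a) We use the following result of [7, 14]. There is an absolute constant $C_0$ such that, for $L'\ge\log2$ and $k\ge C_0L'$, a polynomial-time estimator $c$ based on $k$ observations satisfies
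$$|c-\mu|\le R_0:=C_0\big(\sqrt\tau+\sqrt{2\sigma^2L'}\big)/\sqrt k$$
with probability at least $1-e^{-L'}$.

Put $\kappa=L/n$, which we may assume is small, and choose
$$L'=L+\log(1/\kappa),\qquad L''=L-\log(1-\kappa),\qquad k=\lceil n\kappa^{1/4}\rceil.$$
Then $e^{-L'}+e^{-L''}=\delta$, $L'=O(L\log(1/\kappa))$ and $L''=(1+O(\kappa))L$.

Compute $c$ from the first $k$ observations. Conditionally on these, the remaining vectors $X_t-c$ are i.i.d. with second-moment matrix $\Sigma+(\mu-c)(\mu-c)^\top$. Apply Theorem 1(a) to them with parameters $\sigma^2+R_0^2$, $\tau+R_0^2$ and $L''$, and add $c$ to the output. With probability at least $1-\delta$, the error is at most
$$\frac{\sqrt\tau+\sqrt{2\sigma^2L''}+R_0(1+\sqrt{2L''})}{\sqrt{n-k}}.$$
The last term of the numerator is $O(\kappa^{3/8}\sqrt{\log(1/\kappa)})$ times $\sqrt\tau+\sqrt{2\sigma^2L}$. Since $k/n=O(\kappa^{1/4})$, part (a) follows.

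(b) We use a geometric grid, as in [15]. For small $a>0$, apply (a) at the times $n_j=\lceil(1+a)^j\rceil$, with failure probabilities $\delta_j\propto j^{-1-a}$ summing to $\delta$. For $n_j\le t<n_{j+1}$, report the estimate from time $n_j$. Then $t\le(1+a)n_j$ and
$$\log(1/\delta_j)\le(1+a)\log(C_a\log t/\delta).$$
After enlarging $C_a$, part (a) applies with factor at most $1+a$ for all $t\ge C_aL$. Choose $a$ with $(1+a)^2\le1+\eta$. ∎

The same grid turns Theorem 1(b) into a confidence sphere sequence under martingale dependence.

## 6. Proof of Theorem 3

For $x_1,\dots,x_n,m\in\mathbb R^d$, define
$$W(m)=\max_{(\zeta_0,\zeta)\in\mathbb C^{1+d}\setminus\{0\}}\ \frac{\prod_j|\zeta_0+\zeta\cdot(x_j-m)|^{2/n}}{|\zeta_0|^2+|\zeta|^2},$$
where the dot product is bilinear. The function $W$ is continuous and tends to infinity with $|m|$. Its sublevel sets will be our confidence sets. Allowing complex $\zeta$ is what removes Jung's factor.

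**Lemma 7.** For $\kappa\ge1$, the set $\{W\le\kappa\}$ lies in a ball of radius $\sqrt{\kappa^2-1}$.

*Proof.* We may assume that the set has at least two points. Translate so that its smallest enclosing ball has center $0$ and radius $a$. Put $c=\sqrt{1+a^2}$. We must show that $c\le\kappa$.

Let $\Pi(b_0,b)=\prod_j(b_0+i\,b\cdot x_j/c)$. Fix a maximizer $(b_0,b)$ of $|\Pi|$ on the real unit sphere. The maximum is at least $|\Pi(1,0)|=1$.

For a unit vector $u$, write $b=b_1u+b_\perp$ with $b_\perp\perp u$. For $\varphi\in\mathbb C$, set
$$\beta_0=b_0\cos\varphi-b_1\sin\varphi,\qquad\beta_1=b_0\sin\varphi+b_1\cos\varphi,\qquad f_u(\varphi)=\Pi(\beta_0,\beta_1u+b_\perp).$$
The derivative $f_u'(0)=-(b\cdot u)\partial_0\Pi+b_0\,u\cdot\nabla_b\Pi$ is linear in $u$. Hence there is a real vector $g$ with
$$\frac d{d\eta}\log|f_u(i\eta)|\Big|_{\eta=0}=g\cdot u\quad\text{for all unit }u.$$

The center of a smallest enclosing ball lies in the convex hull of its contact points. So some point $m=au$ of the set satisfies $g\cdot u\ge0$.

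The function $f_u$ is entire and periodic. By Hadamard's three-lines theorem,
$$T(\eta)=\log\max_{t\in\mathbb R}|f_u(t+i\eta)|$$
is convex. We have $T(\eta)\ge\log|f_u(i\eta)|$, with equality at $0$ by the choice of $(b_0,b)$. Thus $T(\eta)\ge T(0)\ge0$ for $\eta\ge0$.

Choose $\eta$ with $\sinh2\eta=a$, and then $\varphi=t+i\eta$ with $|f_u(\varphi)|\ge1$. Set
$$\zeta=i(\beta_1u+b_\perp)/c,\qquad\zeta_0=\beta_0+\zeta\cdot m.$$
The numerator in the definition of $W(m)$ is then $|f_u(\varphi)|^{2/n}\ge1$. Direct calculation gives
$$|\beta_0|^2+|\beta_1|^2=(b_0^2+b_1^2)\cosh2\eta,\qquad 2\operatorname{Re}(i\beta_1\overline{\beta_0})=-(b_0^2+b_1^2)\sinh2\eta.$$
Therefore
$$|\zeta_0|^2+|\zeta|^2=(b_0^2+b_1^2)\Big(c-\frac{a^2}c\Big)+\frac{|b_\perp|^2}{c^2}\le\frac1c.$$
So $\kappa\ge W(m)\ge c$. ∎

**Lemma 8.** Let $0<\rho<1$. Suppose the $x_j$ have conditional mean $m$ and conditional covariances of norm at most $\rho$ and trace at most $\rho r$. Then $\mathbb EW(m)^n\le(1-\rho)^{-r}$.

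*Proof.* Give polynomials the norm $\|\sum c_\alpha\zeta^\alpha\|^2=\sum\alpha!\,|c_\alpha|^2$, a form of the Bombieri norm [2]. Multiplication by $\zeta_j$ is adjoint to $\partial_j$. Consequently, for $G$ homogeneous of degree $k$ and $z\in\mathbb R^d$,
$$\|(z\cdot\zeta)G\|^2=|z|^2\|G\|^2+\|z\cdot\nabla G\|^2,\qquad\sum_j\|\partial_jG\|^2=k\|G\|^2.$$
Cauchy–Schwarz also gives $|G(\zeta)|^2\le\|G\|^2|\zeta|^{2k}/k!$.

Let $G_{t,k}$ be the degree-$k$ part of $\prod_{j\le t}(1+\zeta\cdot(x_j-m))$. Then
$$G_{t,k}=G_{t-1,k}+\big(\zeta\cdot(x_t-m)\big)G_{t-1,k-1}.$$
The cross term in the squared norm has conditional mean zero, so
$$\mathbb E\|G_{t,k}\|^2\le\mathbb E\|G_{t-1,k}\|^2+\rho(r+k-1)\,\mathbb E\|G_{t-1,k-1}\|^2.$$
By induction, $\mathbb E\|G_{n,k}\|^2\le\binom nk\rho^k\,r(r+1)\cdots(r+k-1)$.

Another application of Cauchy–Schwarz gives
$$\Big|\sum_k\zeta_0^{n-k}G_{n,k}(\zeta)\Big|^2\le(|\zeta_0|^2+|\zeta|^2)^n\sum_k\frac{\|G_{n,k}\|^2}{k!\binom nk}.$$
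The last sum therefore bounds $W(m)^n$. Its expectation is at most $\sum_{k\ge0}\binom{r+k-1}k\rho^k=(1-\rho)^{-r}$. ∎

**Upper bound.** Take $\rho=1-r/\mathcal E$, $x_j=\sqrt\rho\,X_j/\sigma$ and $\kappa^2=1+\rho R^2/\sigma^2$. Output $\sigma/\sqrt\rho$ times the center of the smallest ball containing $\{W\le\kappa\}$, or $0$ if this set is empty. Lemmas 7 and 8, Markov's inequality and the bound $1+\rho t\ge(1+t)^\rho$ give
$$\mathbb P(|\hat\mu-\mu|>R)\le(1-\rho)^{-r}\kappa^{-n}\le(1-\rho)^{-r}e^{-\rho\mathcal E}=(e\mathcal E/r)^re^{-\mathcal E}.$$

**Lower bound.** This is the one-dimensional two-point argument; compare [10]. Consider the two laws on $\{\pm\sqrt{\sigma^2+R^2}\}$ with means $\pm R$. Both have variance $\sigma^2$.

Define $\eta$ by $\sinh\eta=R/\sigma$, so that $\mathcal E=n\log\cosh\eta$. Relative to uniform signs with sum $T$, the two sample likelihoods are $e^{\pm\eta T-\mathcal E}$. For any estimator, the two probabilities of an error of at least $R$ therefore sum to at least
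$$\mathbb E_{\rm unif}\,e^{-\eta|T|-\mathcal E}\ge e^{-\eta\sqrt n-\mathcal E}.$$
Finally,
$$\eta=\log\cosh\eta+\log(1+\tanh\eta)\le\mathcal E/n+\sqrt{2\mathcal E/n}.$$
Applying this to radii decreasing to $R$ gives the stated bound for errors exceeding $R$. ∎
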